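\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\calE{\mathcal{E}}
\newcommand\calF{\mathcal{F}}
\newcommand\calK{\mathcal{K}}
\newcommand\calM{\mathcal{M}}
\newcommand\calU{\mathcal{U}}
\newcommand\calW{\mathcal{W}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Algebraic hulls of linear cocycles over expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $A$ be a H\"older, smooth or analytic matrix cocycle over an expanding
map with a Gibbs measure. We show that the measurable algebraic hull of $A$
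is the stabilizer of the Lyapunov flag in the H\"older, smooth or analytic
hull. Neither fiber bunching nor irreducibility is assumed, and the
Gol'dsheid--Margulis simplicity theorem extends as a consequence to all such
cocycles. The main tool is Ledrappier's invariance principle. As an
application we solve a problem of Damanik: for Schr\"odinger operators over
the doubling map, every nonconstant trigonometric polynomial potential has
Lyapunov exponent bounded away from zero, uniformly in the energy.
\end{abstract}

\section{Introduction}

The algebraic hull of a linear cocycle was introduced by Zimmer \cite{Zim}
as a substitute, in ergodic theory, for the Zariski closure of a linear
group. It is the smallest algebraic group into which the cocycle can be moved
by a measurable change of frame. It accounts for every invariant measurable
tensor or subbundle, and hence for the multiplicities of the Lyapunov
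exponents. It is also hard to compute, because the invariant objects of a
smooth cocycle can be very rough. Over the doubling map, for instance, the
cocycle
$\left(\begin{smallmatrix} 2 & \cos 2\pi x \\ 0 & 1\end{smallmatrix}\right)$
preserves a line field given by a Weierstrass function.

Admitting only H\"older, smooth or analytic structures leads to a larger
hull, which can often be found by algebra. For products of independent
matrices its role is played by the Zariski closure of the group they
generate. Gol'dsheid and Margulis \cite{GM}, building on Guivarc'h and Raugi
\cite{GR}, proved that the Lyapunov spectrum is simple when this closure
contains $\SL_d(\RR)$. For cocycles which are not locally constant there are
the criteria of Bonatti and Viana \cite{BV} and of Avila and Viana \cite{AV}.
These require invariant holonomies, which are usually obtained from
\emph{fiber bunching}, the condition that the nonconformality of the cocycle
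be weaker than the expansion of the base. Without bunching, Viana \cite{Via}
showed that the extreme exponents are generically distinct, but this does not
determine the multiplicities or the hull of a given cocycle.

We determine the measurable hull of every cocycle over an expanding base in
terms of the regular one. Let $f\colon X \to X$ be an expanding map or a
mixing one-sided subshift of finite type, $\mu$ a Gibbs measure, and $\hat X$
the natural extension. Let $A\colon X \to \GL_d(\RR)$ be of class $C^r$, where
$0 < r \leq \infty$ or $r = \omega$, and let $G$ be its $C^r$ hull. In
suitable measurable frames belonging to the invariant $G$-structure, the
Oseledets splitting over $\hat X$ becomes a fixed decomposition
$\RR^d = V_1 \oplus \cdots \oplus V_k$, with exponents
$\lambda_1 > \cdots > \lambda_k$. (See Section~\ref{sec:def} for details.)

\begin{theorem} \label{thm:main}
The measurable hull of $A$ over $(X,\mu)$ is the stabilizer in $G$ of the
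Lyapunov flag
$V_k \subset V_{k-1} \oplus V_k \subset \cdots \subset \RR^d$.
The measurable hull over $\hat X$ is the subgroup of $G$ preserving every
$V_i$.
\end{theorem}

Thus the Lyapunov flag is the only source of invariant structures that are
measurable but not $C^r$. Let $\Lambda$ be the endomorphism acting on $V_i$ by
$\lambda_i$; it belongs to the Lie algebra of $G$.

\begin{cor} \label{cor:GM}
If $G$ is reductive and Zariski connected, then for every Gibbs measure,
$\Lambda$ lies in an open Weyl chamber and the measurable hull over $X$ is a
minimal parabolic subgroup of $G$. If $G \supseteq \SL_d(\RR)$ or
$G = \Sp_d(\RR)$, then all Lyapunov exponents are simple.
\end{cor}

The earlier results closest to Theorem~\ref{thm:main} concern cocycles with a
single exponent, for which it says that the two hulls agree. They include the
regularity theorems of Liv\v{s}ic \cite{Liv} for scalar cocycles and of Parry
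and Pollicott \cite{PP} for compact groups. They also include the continuity
of invariant subbundles and conformal structures for fiber bunched cocycles
with one exponent, due to Kalinin and Sadovskaya \cite{KS}, and Butler's work
\cite{But} on conformal structures without bunching. With several exponents,
such regularity statements fail even for bunched cocycles; see \cite{PW} and
the discussion in \cite{KS2}. Much of this literature treats invertible
systems. Theorem~\ref{thm:main} applies to a two-sided shift when the cocycle
depends only on the future, which can be arranged under fiber bunching
\cite{BV}. We do not treat unbunched cocycles over Anosov diffeomorphisms.

The proof compares the Lyapunov flag, which is defined on $X$, with the
fastest Oseledets space, which is defined only on $\hat X$ but is $C^r$ along
unstable leaves. This use of opposite filtrations is a technique of de~Jong
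\cite{dJ} for Frobenius modules, carried over to overconvergent
$F$-isocrystals by Kedlaya \cite{Ked}. In that subject,
Theorem~\ref{thm:sub} below corresponds to results of Tsuzuki \cite{Tsu} and
D'Addezio \cite{DA}, and Theorem~\ref{thm:main} corresponds to the
parabolicity theorem of \cite{DA}, from which we take the idea of passing from
subobjects to groups. No $p$-adic result is needed. The dynamical input is the
invariance principle of Ledrappier \cite{Led}, which we apply once in each
direction of time.

The analytic hull can be computed in cases of long-standing interest. Consider
the discrete Schr\"odinger operators with potential $\kappa v(2^n x)$, and let
$L(E)$ be their Lyapunov exponent at energy $E$. Damanik \cite{Dam} asked for
a class of functions $v$ such that $\inf_E L(E) > 0$ for every coupling
$\kappa \neq 0$. For $v = \cos 2\pi x$, positivity is known for large $\kappa$
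by Herman's method \cite{Her}, and for small $\kappa$ away from
$E = 0, \pm 2$ \cite{CS,BS}. See \cite{Zha} for monotone $v$ at large
coupling. At arbitrary coupling, Damanik and Killip \cite{DK} proved
positivity for almost every $E$, and Avila, Damanik and Zhang \cite{ADZ} for
$E$ outside a discrete set. We show (Theorem~\ref{thm:schr}) that every
nonconstant trigonometric polynomial has the required property. The same is
false for analytic functions.

\section{Definitions and notation} \label{sec:def}

Throughout, $f\colon X \to X$ is either a $C^\infty$ expanding map of a closed
connected manifold, or a topologically mixing one-sided subshift of finite
type with its usual metric. On a subshift, $C^r$ means $r$-H\"older, and
$C^\infty$ means $C^r$ for all finite $r$. We allow $r = \omega$ when $X$ and
$f$ are real analytic. A \emph{Gibbs measure} $\mu$ is the equilibrium state
of a H\"older potential. The facts recalled in the next two paragraphs are
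standard; see \cite{PU}.

Every nonempty open set is mapped onto $X$ by an iterate of $f$. The measure
$\mu$ is ergodic and has full support, and the Jacobian of $f$ with respect to
$\mu$ is bounded away from $0$ and $\infty$. We write points of the natural
extension $(\hat X, \hat f, \hat\mu)$ as $\hat x = (x_0, x_1, \dots)$ with
$f(x_{n+1}) = x_n$. Objects on $X$ are regarded as objects on $\hat X$ by means
of $x_0$.

Fix a Markov partition of small diameter; its boundary is $\mu$-null. The
\emph{past} of $\hat x$ is the sequence $\eta = (R_0, R_1, \dots)$ of pieces
with $x_n \in R_n$. If $T$ denotes the shift on the space $\Omega$ of pasts,
then $(\hat X, \hat f^{-1})$ is, modulo null sets, the natural extension of
$(\Omega, T)$. A past determines inverse branches $g_n$ of $f^n$, defined on a
fixed neighborhood of $R_0$, with $g_n(R_0) \subseteq R_n$. The points with
this past form the \emph{plaque} $\{(g_n y)_{n \geq 0} : y \in R_0\}$. In the
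coordinate $y$, the conditional measure of $\hat\mu$ on almost every plaque is
equivalent to $\mu|_{R_0}$.

For functions near $R_0$, let $\|\cdot\|$ denote the $C^r$ norm if $r$ is
finite, and the supremum norm on a small complex neighborhood if $r = \omega$.
If $r = \infty$, each estimate is to be read for every finite $r$. The inverse
branches contract exponentially, together with their derivatives and their
complex extensions. Hence there are $C > 0$ and $\theta < 1$ such that
\begin{equation} \label{eq:contract}
\| A \circ g_n - A(x_n) \| \leq C \theta^n
\end{equation}
for all $n$ and all $\hat x$ in the plaque.

An \emph{algebraic group} is a Zariski closed subgroup of $\GL_d(\RR)$, and
representations are rational. We use Chevalley's theorem that an algebraic
subgroup is the stabilizer of a line in some representation. We also use the
fact that orbits of algebraic actions are locally closed submanifolds, so that
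orbit spaces are countably separated \cite[Chapters~2--3]{Zim}.

A \emph{reduction} of $A$ is a pair $(H,\phi)$, with $H$ an algebraic group and
$\phi$ a map to $\GL_d(\RR)/H$ such that $\phi(fx) = A(x)\phi(x)$. We consider
three kinds: $C^r$ on $X$, measurable on $X$, and measurable on $\hat X$. We
say that $(H',\phi')$ \emph{refines} $(H,\phi)$ if $H' \subseteq H$ and $\phi'$
projects to $\phi$. By the descending chain condition, each reduction has a
minimal refinement of the same kind. A representation $V$ of $\GL_d(\RR)$ turns
$A$ into a $C^r$ cocycle with fiber $V$.

\begin{lemma} \label{lem:dict}
Let $(H,\phi)$ be a minimal reduction of one of the three kinds. Then the
invariant subbundles of the same kind of the cocycle with fiber $V$ are
precisely the fields $\phi(\cdot)U$, with $U \subseteq V$ an $H$-stable
subspace.
\end{lemma}
\begin{proof}
These fields are clearly invariant. Conversely, an invariant subbundle $\calU$
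gives an invariant map $x \mapsto \phi(x)^{-1}\calU(x)$ to the set of
$H$-orbits in a Grassmannian of $V$. In the measurable cases this map is
almost everywhere constant, by ergodicity. In the $C^r$ case, let $O$ be its
value at a point with dense forward orbit. All values lie in $\overline{O}$,
and $O$ is open in $\overline{O}$. The set where the value is $O$ is therefore
open, nonempty and forward invariant, so it is all of $X$.

Choose $U$ in the resulting orbit. Then
$x \mapsto \{g \in \phi(x) : gU = \calU(x)\}$ is a refinement of the same kind,
whose group is the stabilizer of $U$ in $H$. By minimality, that group is $H$.
\end{proof}

Together with Chevalley's theorem, the lemma shows that the group of a minimal
reduction is conjugate into the group of any other reduction of the same kind.
It is thus unique up to conjugacy, and is called the \emph{hull}. We fix a
minimal $C^r$ reduction, with group $G$. We refine it to a minimal measurable
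reduction over $X$, with group $H$, and then to a minimal measurable reduction
$(\hat H, \hat\phi)$ over $\hat X$. So $\hat H \subseteq H \subseteq G$.

We refer to \cite{Arn} for the Oseledets theorem. By Lemma~\ref{lem:dict}, the
Oseledets spaces of $A$ have the form $\hat\phi(\cdot)V_i$ for an
$\hat H$-stable decomposition $\RR^d = \bigoplus V_i$. This defines the $V_i$
and the endomorphism $\Lambda$ of the introduction. Let $Z \subseteq G$ be the
subgroup preserving every $V_i$, and let $P \subseteq G$ be the stabilizer of
the Lyapunov flag. Since that flag is determined by forward growth rates, it
is defined over $X$. Hence
\[
\hat H \subseteq Z, \qquad H \subseteq P,
\]
and Theorem~\ref{thm:main} asserts that both inclusions are equalities.

Oseledets splittings are compatible with duals, tensor products and direct
summands. So for every representation $V$, the Oseledets spaces correspond to
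the eigenspaces of $\Lambda$ on $V$. We write $V^+$ for the eigenspace of the
largest eigenvalue. An invariant line field lies in a single Oseledets space,
because its forward and backward exponents agree by Birkhoff's theorem.
Applying this to a line with stabilizer $\hat H$, we find
\begin{equation} \label{eq:torus}
\exp(t\Lambda) \in \hat H \qquad (t \in \RR).
\end{equation}

We need the following form of the invariance principle. It is
\cite[Theorem~1]{Led}, applied to a family of Dirac measures on the projective
space of an exterior power; see also \cite{BGV,Led2}.

\begin{prop}[Ledrappier] \label{prop:led}
Let $B$ be a measurable linear cocycle over an ergodic measure preserving
transformation of a standard probability space, with $\log\|B^{\pm 1}\|$
integrable. If all Lyapunov exponents of $B$ are equal, then every invariant
measurable subbundle over the natural extension is the pullback of one over
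the original space.
\end{prop}

\section{Sections along plaques}

In this section and the next, $A$ is any $C^r$ cocycle, $\lambda$ is its
largest exponent, and $E^+$ is the corresponding Oseledets bundle over
$\hat X$. We show that invariant subbundles of $E^+$ are $C^r$ along plaques.
No holonomy on the whole fiber is needed for this.

Given $\hat x$ and $0 \leq n \leq m$, put
\[
Q_{n,m} = A(x_{n+1}) \cdots A(x_m), \qquad
\Pi_{n,m} = (A \circ g_{n+1}) \cdots (A \circ g_m),
\]
and $\Delta_m = A \circ g_m - A(x_m)$. The function $\Pi_{n,m}$ depends only on
the past of $\hat x$. By the Oseledets theorem in its tempered form, almost
every $\hat x$ has the property that for each $\epsilon > 0$,
\begin{equation} \label{eq:temper}
\|Q_{n,m}\| \leq C e^{\lambda(m-n) + \epsilon m} \qquad (0 \leq n \leq m).
\end{equation}
Call $\hat x$ \emph{regular} if it satisfies \eqref{eq:temper} and the
conclusions of the Oseledets theorem, and if its orbit avoids the boundary of
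the partition. Fix $\epsilon$ with $\theta e^{3\epsilon} < 1$. Below, $C$
denotes constants that do not depend on $n$ or $m$.

The first lemma is a $C^r$ version of an estimate of Kalinin \cite{Kal}.

\begin{lemma} \label{lem:growth}
If $\hat x$ is regular, then
$\|\Pi_{n,m}\| \leq C e^{\lambda(m-n) + \epsilon m}$.
\end{lemma}
\begin{proof}
Telescoping gives
\[
\Pi_{n,m} = Q_{n,m} + \sum_{j=n+1}^m \Pi_{n,j-1} \Delta_j Q_{j,m}.
\]
Fix $n$ and set $p_m = e^{-\lambda(m-n) - \epsilon m}\|\Pi_{n,m}\|$. By
\eqref{eq:contract} and \eqref{eq:temper},
\[
p_m \leq C + C \sum_{j=n+1}^m (\theta e^\epsilon)^j p_{j-1}.
\]
Induction on $m$ yields
$p_m \leq C \prod_{j=n+1}^m (1 + C(\theta e^\epsilon)^j)$, which is bounded.
\end{proof}

\begin{lemma} \label{lem:sections}
To almost every past $\eta$ one can attach, measurably, a vector space
$\calE(\eta)$ of $C^r$ maps $R_0 \to \RR^d$ with the following properties.
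\begin{enumerate}
\item[(a)] For every regular $\hat x$ with past $\eta$, evaluation at $x_0$ is
an isomorphism $\calE(\eta) \to E^+(\hat x)$.
\item[(b)] The map $s \mapsto (As) \circ g_1$ is an isomorphism
$\calE(T\eta) \to \calE(\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat x$ be regular and $\xi \in E^+(\hat x)$. Put
$\xi_n = Q_{0,n}^{-1}\xi$, so that $\|\xi_n\| \leq e^{-\lambda n + o(n)}$. We
have
\[
\Pi_{n,m+1}\xi_{m+1} - \Pi_{n,m}\xi_m = \Pi_{n,m}\Delta_{m+1}\xi_{m+1},
\]
and by Lemma~\ref{lem:growth} this has norm at most
$C e^{-\lambda n}(\theta e^{2\epsilon})^m$. Hence
$t_n = \lim_m \Pi_{n,m}\xi_m$ exists in the $C^r$ topology, and
\begin{equation} \label{eq:close}
\|t_n - \xi_n\| \leq C e^{-\lambda n}(\theta e^{2\epsilon})^n.
\end{equation}
Define $s_{\hat x}(\xi) = t_0$. This is linear in $\xi$, takes the value $\xi$
at $x_0$, and equals $\Pi_{0,n}t_n$ for every $n$.

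Let $\hat y$ be another regular point of the same plaque, and put
$\xi' = t_0(y_0)$. The backward iterates of $\xi'$ along $\hat y$ are
$\xi'_n = t_n(y_0)$. By \eqref{eq:close} they have norm at most
$e^{-\lambda n + o(n)}$, so $\xi' \in E^+(\hat y)$. Moreover
\[
\|\Pi_{0,n}(\xi'_n - \xi_n)\| \leq C(\theta e^{3\epsilon})^n \to 0,
\]
so $s_{\hat y}(\xi') = s_{\hat x}(\xi)$. Thus the image $\calE(\eta)$ of
$s_{\hat x}$ depends only on the past $\eta$, and (a) holds. Measurability is
clear from the limit formula. Finally,
$t_1 = s_{\hat f^{-1}\hat x}(\xi_1) \circ g_1$ on $R_0$, so the identity
$t_0 = \Pi_{0,1}t_1$ gives (b).
\end{proof}

\begin{prop} \label{prop:plaque}
Let $F \subseteq E^+$ be an invariant measurable subbundle over $\hat X$. There
are subspaces $\calF(\eta) \subseteq \calE(\eta)$ such that for almost every
$\hat x$, with past $\eta$,
\[
F(\hat x) = \{ s(x_0) : s \in \calF(\eta) \}.
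\]
\end{prop}
\begin{proof}
Give $\calE(\eta)$ the inner product of $L^2(R_0,\mu)$ and choose orthonormal
bases measurably. Let $B(\eta)\colon \calE(\eta) \to \calE(T\eta)$ be the inverse
of the map in Lemma~\ref{lem:sections}(b). This is a cocycle over $(\Omega,T)$.
Evaluation conjugates its pullback to $\hat X$ with the cocycle
$A^{-1}|_{E^+}$ over $\hat f^{-1}$. It suffices to check that $B$ satisfies the
hypotheses of Proposition~\ref{prop:led}.

Since $A$ and the Jacobian of $f$ are bounded, so is $\|B^{-1}\|$. In
particular $\log|\det B|$ is bounded below, and its Birkhoff averages converge
to its integral, whether finite or not. Consider the times of return to a set
of positive measure on which the conjugacy and its inverse are bounded. Along
these times the averages have the same limit as those of $A^{-1}|_{E^+}$, so
the integral is finite. If $e$ is the rank of $E^+$, then
$\|B\| \leq |\det B|\,\|B^{-1}\|^{e-1}$. Hence $\log\|B^{\pm 1}\|$ is
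integrable. Comparing norms along the same return times shows that both
extreme exponents of $B$ equal $-\lambda$.
\end{proof}

\section{Regular subbundles}

The sections just constructed depend on a choice of past, but each of them is
a $C^r$ function on an open subset of $X$. We obtain subbundles over $X$ by
taking their span.

\begin{lemma} \label{lem:span}
Let $\calU$ be an invariant measurable subbundle over $X$. For $x \in X$, let
$\calW(x)$ be the set of values $s(x)$, where $s$ runs over the $C^r$ germs at
$x$ such that $s(y) \in \calU(y)$ for almost all $y$ near $x$. Then $\calW$ is
an invariant $C^r$ subbundle, contained in $\calU$ almost everywhere.
\end{lemma}
\begin{proof}
Locally, $f$ and its inverse preserve both $C^r$ functions and $\mu$-null sets.
Hence $A(x)\calW(x) = \calW(fx)$ for every $x$. Germs that are independent at
$x$ remain independent nearby, so the set on which $\dim\calW$ is maximal is
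open. It is also nonempty and forward invariant, so it equals $X$. Germs
giving a basis of $\calW(x)$ therefore form a $C^r$ frame of $\calW$ near $x$,
and this frame lies in $\calU$ almost everywhere.
\end{proof}

\begin{theorem} \label{thm:sub}
\begin{enumerate}
\item[(a)] For every invariant measurable subbundle $\calU$ over $X$, there is
an invariant $C^r$ subbundle $\calW$ with
$\calU \cap E^+ \subseteq \calW \subseteq \calU$.
\item[(b)] For every invariant measurable subbundle $F \subseteq E^+$ over
$\hat X$, there is an invariant $C^r$ subbundle $\calW$ over $X$ with
$\calW \cap E^+ = F$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), take $\calW$ from Lemma~\ref{lem:span}, and apply
Proposition~\ref{prop:plaque} to $\calU \cap E^+$. The conditional measures on
plaques are equivalent to $\mu|_{R_0}$. So for almost every $\eta$, each
$s \in \calF(\eta)$ satisfies $s(y) \in \calU(y)$ for $\mu$-almost all
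$y \in R_0$. By the definition of $\calW$, we then have $s(y) \in \calW(y)$
throughout the interior of $R_0$. This gives $\calU \cap E^+ \subseteq \calW$.

For (b), let $S$ be the sum of the Oseledets spaces other than $E^+$. It is
defined over $X$. The quotient cocycle on $\RR^d/S$ is bounded, has bounded
inverse, and has the single exponent $\lambda$. By Proposition~\ref{prop:led},
the image of $F$ in this quotient is defined over $X$, and hence so is
$\calU = F \oplus S$. Now apply (a), noting that $\calU \cap E^+ = F$.
\end{proof}

\section{Subbundles to subgroups}

We now apply Theorem~\ref{thm:sub} in all representations $V$ of $\GL_d(\RR)$.
By Lemma~\ref{lem:dict}, it has the following two consequences.
\begin{enumerate}
\item[(A)] If $U \subseteq V$ is $H$-stable, there is a $G$-stable $W$ with
$U \cap V^+ \subseteq W \subseteq U$.
\item[(B)] Every $\hat H$-stable subspace of $V^+$ is the intersection of $V^+$
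with a $G$-stable subspace. In particular it is $Z$-stable.
\end{enumerate}

Choose a basis adapted to $V_1, \dots, V_k$, in this order, and put
$M = \prod_i \GL(V_i)$, so that $Z = G \cap M$. Let $\chi$ be the character
$\prod_i (\det_{V_i})^{k-i}$ of $M$. The simple roots of $M$ vanish on
$\Lambda$, and the other simple roots of $\GL_d$ are positive on it.
Consequently, if $V$ is irreducible with highest weight $\nu$, then $V^+$ is
the irreducible representation of $M$ with highest weight $\nu$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with $\hat H = Z$. Write $\hat H$ as the stabilizer in $M$ of a line
$\ell$ in a representation $Y$ of $M$. By \eqref{eq:torus}, $\ell$ lies in an
eigenspace of $\Lambda$. That eigenspace is $M$-stable, so we may assume that
$\Lambda$ acts on $Y$ by a scalar.

For large $n$, the highest weights of the irreducible summands of
$Y \otimes \chi^n$ are dominant for $\GL_d$. Let $V$ be the sum of the
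corresponding irreducible representations of $\GL_d$. On all of them $\Lambda$
has the same largest eigenvalue, so $V^+ \cong Y \otimes \chi^n$. By (B), $Z$
preserves $\ell \otimes \chi^n$. Thus $Z \subseteq \hat H$.

Next we prove $H = P$. Let $N$ be the group of block lower triangular unipotent
matrices, so that $P = G \cap NM$. If $g = um \in P$ with $u \in N$ and
$m \in M$, then
\[
m = \lim_{t \to +\infty} \exp(t\Lambda)\, g \exp(-t\Lambda)
\]
lies in $G \cap M = Z$, by \eqref{eq:torus}. As $Z = \hat H \subseteq H$, we
obtain
\[
P = (G \cap N)Z, \qquad H = (H \cap N)Z.
\]

Let $V$ be the irreducible representation of highest weight $\chi$, and let
$\xi$ span the line $V^+$. For any $n$, apply (A) to the span of
$H\xi^{\otimes n}$ in $V^{\otimes n}$. It shows that this span contains
$G\xi^{\otimes n}$. In other words, every homogeneous polynomial vanishing on
$H\xi$ vanishes on $G\xi$. So in $\PP(V)$, the Zariski closure of
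$H[\xi] = (H \cap N)[\xi]$ contains $(G \cap N)[\xi]$.

The stabilizer of $[\xi]$ in $\GL_d$ is the block upper triangular group.
Hence $u \mapsto u[\xi]$ is an isomorphism of $N$ onto a locally closed
subvariety of $\PP(V)$, the big cell of the flag variety. Since $H \cap N$ is
Zariski closed in $N$, we conclude that $G \cap N = H \cap N$. Thus $H = P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GM}]
The measurable hull of a cocycle over an ergodic action of $\ZZ$ is amenable
\cite[\S 9.2]{Zim}. So $Z = \hat H$, which is the centralizer of $\Lambda$ in
$G$, contains no closed subgroup locally isomorphic to $\SL_2(\RR)$.

Suppose $G$ is reductive and Zariski connected, and choose a maximal split
torus containing $\exp(\RR\Lambda)$. A restricted root vanishing on $\Lambda$
would provide such a subgroup. Hence $\Lambda$ is in an open chamber, and the
parabolic subgroup $P$ is minimal. For $\Sp_d(\RR)$, this says that the
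eigenvalues of $\Lambda$ are simple. If $G \supseteq \SL_d(\RR)$, then $Z$
contains each $\SL(V_i)$, which forces $\dim V_i = 1$.
\end{proof}

To recover the theorem of \cite{GM} for finitely many matrices, take a full
shift, let $A$ depend on the first symbol only, and let $r = \infty$. View a
$C^\infty$ reduction $\phi$ as a map to a projective space. For a word $w$ of
length $n$, the distance from $\phi(wy)$ to $\phi(wy')$ decays faster than any
exponential in $n$. These points are carried to $\phi(y)$ and $\phi(y')$ by a
single matrix, whose Lipschitz constant is at most exponential in $n$. So
$\phi$ is constant, and $G$ is the Zariski closure of the group generated by
the values of $A$.

\section{Trigonometric potentials}

In this section $X = \RR/\ZZ$, $f(x) = bx$ for an integer $b \geq 2$, and
$r = \omega$. Let $v$ be a real trigonometric polynomial of degree $n \geq 1$;
any coupling constant is absorbed into $v$. For $E \in \RR$, the Schr\"odinger
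cocycle is
\[
A_E(x) = \begin{pmatrix} E - v(x) & -1 \\ 1 & 0 \end{pmatrix},
\]
with iterates $A_E^k(x) = A_E(b^{k-1}x) \cdots A_E(x)$. Let $L(E)$ be its
largest exponent for Lebesgue measure. In the variable $z = e^{2\pi i x}$, the
function $u = E - v$ is a Laurent polynomial with poles of order $n$ at both
$0$ and $\infty$.

\begin{lemma} \label{lem:riccati}
There are no real analytic maps $m_1, m_2$ from the unit circle to
$\PP^1(\CC)$ such that
\begin{equation} \label{eq:riccati}
m_2(z^b) = u(z) - \frac{1}{m_1(z)}, \qquad
m_1(z^b) = u(z) - \frac{1}{m_2(z)}.
\end{equation}
\end{lemma}
\begin{proof}
Take a counterexample with $n$ minimal. If one of the $m_i$ were identically
$0$ or $\infty$, the other would be identically $\infty$ or $0$, forcing
$u = 0$. So both are nonzero meromorphic functions on an annulus
$\rho^{-1} < |z| < \rho$. The right sides of \eqref{eq:riccati} are functions
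of $z^b$, by the identity theorem, so they extend the $m_i$ to
$\rho^{-b} < |z| < \rho^b$. Repeating this, we extend the $m_i$ to $\CC^*$.

We claim that the $m_i$ are rational. Lift $m_i$ to a holomorphic map
$s_i\colon \CC^* \to \CC^2 \setminus \{0\}$. Then
$A_E(z)s_i(z) = c_i(z)s_{3-i}(z^b)$, where $c_i$ is holomorphic without zeros.
Let $\tau(t)$ be the larger of the means of $\log\|s_1\|$ and $\log\|s_2\|$ on
the circle $|z| = e^t$. The mean of $\log|c_i|$ is affine in $t$, so
\[
\tau(bt) \leq \tau(t) + C(1 + |t|).
\]
Iteration gives $\tau(t) \leq C'(1 + |t|)$. By Jensen's formula, a linear
combination of the coordinates of $s_i$ either vanishes identically or has
finitely many zeros. So $m_i$ is constant or takes each value finitely often,
and the claim follows from Picard's theorem.

Let $d_i$ be the order of the pole of $m_i$ at $\infty$, a zero counting
negatively. If $d_1 \leq 0$, the second equation gives $d_2 = -n$, and then the
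first gives $d_1 = -n$. The same holds if $d_2 \leq 0$. Otherwise
$d_1 = d_2 = n/b$. The same alternative holds at $0$.

In $\CC^*$, the zeros of $m_i(z)$ are the poles of $m_{3-i}(z^b)$, with
multiplicity. Thus $m_1m_2$ has at least as many zeros as poles there, and the
four pole orders at $0$ and $\infty$ have nonnegative sum. Since
$-2n + 2n/b < 0$, all four equal $n/b$.

Now let $\zeta^b = 1$. By \eqref{eq:riccati},
\[
u(z) - u(\zeta z) = \frac{1}{m_i(z)} - \frac{1}{m_i(\zeta z)}.
\]
The left side is a Laurent polynomial and the right side vanishes at $0$ and
$\infty$, so both sides are zero. Hence $u$, $m_1$ and $m_2$ are functions of
$w = z^b$. As functions of $w$ they satisfy \eqref{eq:riccati} with $n$
replaced by $n/b$, contrary to minimality.
\end{proof}

\begin{prop} \label{prop:SL2}
For every $E$, the analytic hull of $A_E$ is $\SL_2(\RR)$.
\end{prop}
\begin{proof}
A proper algebraic subgroup of $\SL_2(\RR)$ preserves a set of one or two
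points of $\PP^1(\CC)$. Indeed, a finite group fixes a point of the upper half
plane, and otherwise one takes the fixed points of its solvable Lie algebra.
A smaller hull would therefore give an invariant analytic field of such sets.

Pull this field back by $x \mapsto 2x$, which commutes with $f$ and replaces
$v(x)$ by $v(2x)$. The field becomes a union of one or two analytic graphs. As
the circle is connected, the cocycle either preserves one of the graphs or
exchanges the two. In both cases we get a solution of \eqref{eq:riccati},
with $m_1 = m_2$ in the first case. This contradicts Lemma~\ref{lem:riccati}.
\end{proof}

\begin{theorem} \label{thm:schr}
Let $v$ be a nonconstant real trigonometric polynomial and let $b \geq 2$.
Then $A_E$ has a positive Lyapunov exponent for every $E \in \RR$ and every
Gibbs measure. For Lebesgue measure, $\inf_{E \in \RR} L(E) > 0$.
\end{theorem}
\begin{proof}
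The first assertion follows from Proposition~\ref{prop:SL2} and
Corollary~\ref{cor:GM}. For large $|E|$ we have the elementary bound
$L(E) \geq \log(|E| - \sup|v| - 1)$. So for the second assertion it suffices to
show that $L$ is lower semicontinuous. We adapt the argument of Furstenberg
and Kifer \cite{FK}, using stationary measures on a space of line fields.

Let $\calM$ be the Polish space of measurable maps $[0,1] \to \PP^1(\RR)$,
under convergence in measure. For $m \in \calM$ and $0 \leq j < b$, put
\begin{align*}
(\Psi_{E,j}m)(x) &= A_E\Big(\frac{x+j}{b}\Big)\, m\Big(\frac{x+j}{b}\Big), \\
\psi_E(m) &= \int_0^1 \log\|A_E(x)m(x)\|\,dx,
\end{align*}
where inside a norm, a line is represented by a unit vector. These maps are
continuous in $m$, and continuous in $E$ uniformly in $m$. Let $\Psi_E$ act on
probability measures on $\calM$ by averaging the $b$ pushforwards. A change of
variables gives, for any such measure $\nu$,
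\begin{equation} \label{eq:sum}
\sum_{l<k} \int \psi_E \, d(\Psi_E^l \nu)
= \iint \log\|A_E^k(x)m(x)\|\,dx\,d\nu(m).
\end{equation}

Let $D$ be the complex disc $|x - \frac12| < 1$. Consider the elements of
$\calM$ which are constant, or which extend meromorphically to $D$ and take a
value in $\{0,1,\infty\}$ at no more than $K$ points of $D$. Let $\calK_K$ be
the closure of this set. Any sequence of nonconstant such functions has a
subsequence along which the exceptional points converge in $\overline{D}$. By
Montel's theorem, a further subsequence converges locally uniformly away from
their limits. Hence $\calK_K$ is compact, and its elements are analytic off a
finite set.

Let $\delta$ be the Dirac mass at the constant field spanned by $e_1 = (1,0)$.
Then $\Psi_E^k\delta$ is the average of the Dirac masses at the fields
\[
x \mapsto [A_E^k((x+j)/b^k)e_1] \qquad (0 \leq j < b^k).
\]
For $k \geq 1$, the map $[A_E^k e_1]$ is a rational function of $z$ of degree
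at most $2nb^k$. It is nonconstant, because by induction on $k$ it has a pole
at $\infty$. Each $z$ equals $e^{2\pi i(x+j)/b^k}$ for at most two pairs
$(x,j)$ with $x \in D$. So the $b^k$ fields together have at most $12nb^k$
exceptional points, and
\begin{equation} \label{eq:tight}
(\Psi_E^k\delta)(\calK_K) \geq 1 - 12n/K \qquad \text{for all $E$ and $k$.}
\end{equation}

Now let $E_i \to E$, with $L(E_i)$ convergent. By \eqref{eq:sum}, we can choose
$k_i \to \infty$ so that the measures
$\nu_i = k_i^{-1}\sum_{l<k_i}\Psi_{E_i}^l\delta$ satisfy
$\int \psi_{E_i}\,d\nu_i \leq L(E_i) + 1/i$. By \eqref{eq:tight}, a subsequence
converges weakly to a probability measure $\nu$ carried by
$\bigcup_K \calK_K$. This measure satisfies $\Psi_E\nu = \nu$ and
$\int\psi_E\,d\nu \leq \lim L(E_i)$.

Since $L(E) > 0$, the cocycle $A_E$ has a stable line field $S \in \calM$. If
$S$ lay in some $\calK_K$, Lemma~\ref{lem:span} would yield an invariant
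analytic line field. This is excluded by Proposition~\ref{prop:SL2} and
Lemma~\ref{lem:dict}. Thus $\nu(\{S\}) = 0$.

Let $h(m)$ be the Lebesgue measure of $\{x : m(x) = S(x)\}$. As $S$ is
invariant, the values of $h$ at the $b^k$ fields
$\Psi_{E,j_k} \cdots \Psi_{E,j_1}m$ are the densities of this set in the
$b$-adic intervals of length $b^{-k}$. By the density theorem, the average of
$h(1-h)$ over these fields tends to $0$. Stationarity of $\nu$ then gives
$\int h(1-h)\,d\nu = 0$. But $h(m) = 1$ only for $m = S$, so $h = 0$ almost
everywhere for $\nu$.

It follows that $k^{-1}\log\|A_E^k(x)m(x)\| \to L(E)$ for almost every $(x,m)$.
Dividing \eqref{eq:sum} by $k$ and using dominated convergence, we get
$L(E) = \int\psi_E\,d\nu \leq \lim L(E_i)$, as required.
\end{proof}

The theorem does not extend to analytic potentials. Put
$m(x) = e^{\cos 2\pi x}$ and $v(x) = -m(bx) - 1/m(x)$. Then $A_0(x)$ sends the
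vector $(m(x),1)$ to $m(x) \cdot (m(bx),1)$, and so
$L(0) = |\int_0^1 \log m\,dx| = 0$.

\end{document}
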